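\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage{amsthm,amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}

\title[X-ray transform without smoothness]{Injectivity of the geodesic X-ray transform without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the geodesic X-ray transform is injective on Lipschitz functions on every simple metric disc. Here simplicity means only that shortest paths are unique and that the boundary is strictly convex and rectifiable. The metric need not be Riemannian, and geodesics may branch. In all dimensions we prove injectivity and a stability estimate for continuous Riemannian metrics whose shortest paths are unique and depend in a Lipschitz way on their endpoints. Earlier results require $g\in C^{1,1}$ or more. The two-dimensional proof replaces Jacobi fields by Lipschitz coordinates on the space of geodesics, which exist because two geodesics change sides at most once.
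\end{abstract}

\maketitle

\section{Introduction}

We show that the geodesic X-ray transform of a simple surface is injective on Lipschitz functions whatever the regularity of the metric (Theorem~\ref{thm:disc}). In higher dimensions a continuous metric tensor suffices if geodesics depend in a Lipschitz way on their endpoints (Theorem~\ref{thm:manifold}). The question of how much regularity injectivity requires was raised in~\cite{IK} and pursued in~\cite{IKL,KMS}. These works need at least $g\in C^{1,1}$, which is the last H\"older class where initial data determine a geodesic~\cite{Hartman}. We go below this threshold by labelling geodesics by their endpoints.

The proof of Theorem~\ref{thm:disc} has two steps. First, an energy identity expresses an $L^2$ norm of a function as an integral over pairs of points. Second, this integral is non-positive when the function is in the kernel of the transform. In smooth geometry the second step rests on the positivity of the index form. Our spaces have no curvature, no Jacobi fields and no tangent bundle, but two geodesics still change sides at most once. We use this to construct Lipschitz coordinates on the space of geodesics. The sign then follows from Rademacher's theorem and an inequality for vectors in the plane.

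\subsection{Main results}

A metric space $(M,d)$ is \emph{uniquely geodesic} if any two points $x,y$ are joined by exactly one path of length $d(x,y)$. We write $[x,y]$ for this segment and $\gamma_{x,y}\colon[0,1]\to M$ for its constant speed parametrization. If $M$ is also a topological manifold with boundary, the X-ray transform of a continuous function $f\colon M\to\R$ is
\[
If(p,q)=\int_{[p,q]}f\,\der s,\qquad p,q\in\partial M.
\]
A \emph{simple disc} is a uniquely geodesic closed disc with strictly convex and rectifiable boundary. The precise definition, and that of mean variation, are in section~\ref{sec:prelim}.

\begin{theorem}\label{thm:disc}
Let $M$ be a simple disc. Let $f\colon M\to\R$ be Lipschitz or, more generally, continuous with finite mean variation. If $If=0$, then $f=0$.
\end{theorem}

The theorem applies to continuous Riemannian metrics, reversible Finsler metrics and metrics with cone points, as long as they are simple. It has no quantitative hypothesis in place of the absence of conjugate points. Uniqueness of shortest paths cannot just be dropped: the top of a tall bump in a flat disc is avoided by all shortest paths between boundary points.

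On a smooth simple manifold geodesics depend smoothly on their endpoints. Our second theorem assumes a Lipschitz version of this property, and no convexity of the boundary.

\begin{theorem}\label{thm:manifold}
Let $M$ be a compact connected smooth manifold with boundary, $n\coloneqq\dim M\ge2$, and let $g$ be a continuous Riemannian metric on $M$. Suppose that its length metric $d$ is uniquely geodesic and that for some $C_0$
\begin{equation}\label{eq:L}
d(\gamma_{x,y}(t),\gamma_{x,z}(t))\le C_0\,t\,d(y,z)
\end{equation}
for all $x,y,z\in M$ and $t\in[0,1]$. Then there is $C$ so that for every Lipschitz function $f$ the transform $If$ is Lipschitz and
\begin{equation}\label{eq:stability}
\int_M f^2\,\der\Vol_g\le C\int_{\partial M}\int_{\partial M}\frac{\abs{\nabla_pIf}\abs{\nabla_qIf}}{d(p,q)^{n-2}}\,\der q\,\der p .
\end{equation}
In particular, $I$ is injective on Lipschitz functions.
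\end{theorem}

\begin{corollary}\label{cor:cat}
Let $g$ be a continuous Riemannian metric on a compact smooth manifold with boundary, of dimension $n\ge2$. If its length metric is CAT(0), then~\eqref{eq:stability} holds and $I$ is injective on Lipschitz functions.
\end{corollary}

The corollary covers all uniform limits of smooth CAT(0) metrics. One example is the $C^{1,\alpha}$ metric $\der y^2+(1+\abs y^{1+\alpha})^2\der x^2$ on a disc, $0<\alpha<1$, whose geodesics branch. Others are $e^{2\lambda}(\der x^2+\der y^2)$ with $\lambda$ continuous and subharmonic, and $\der r^2+a(r)^2g_{S^{n-1}}$ on a ball, with $a$ convex and $a(r)=r$ near $0$.

Our theorems require some regularity of $f$, so they do not contain the $L^p$ results of~\cite{IKL,KMS}. We do not know whether $I$ is injective on all continuous functions in our generality, nor whether~\eqref{eq:L} can be omitted when $n\ge3$.

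\subsection{Related results}

Injectivity on smooth simple manifolds goes back to Mukhometov~\cite{Muk} in dimension two, and to Mukhometov--Romanov~\cite{MR} and Bernstein--Gerver~\cite{BG} in general; see~\cite{PSU}. In smooth geometry estimate~\eqref{eq:stability} and the identity behind it are classical. The point of Theorem~\ref{thm:manifold} is that the argument can be carried out without differentiating $g$.

Ilmavirta and Kykk\"anen~\cite{IK} proved injectivity on Lipschitz functions for simple $C^{1,1}$ metrics. Their notion of simplicity includes uniform positivity of the index form and a Lipschitz condition on the exit time, in addition to uniqueness of geodesics. Injectivity on $L^2$ was proved for $g\in C^{n+8}$ by Ilmavirta, Kykk\"anen and Lam~\cite{IKL}, and on $L^p$, $1<p<\infty$, for $g\in C^{5,\alpha}$ by Kirkkopelto, Manu and Salo~\cite{KMS}. Both papers show that a function in the kernel is Lipschitz and then apply~\cite{IK}. Tensor tomography and boundary distances in finite regularity are studied in~\cite{IK2,Lam}.

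Two of our tools come from other areas. Crofton measures for rough planar metrics appear in work on Hilbert's fourth problem~\cite{Amb,Alex}; see~\cite{Cos} for a recent account. We prove the version we need because our geodesics may branch. The idea that a bound on sign changes makes a set a graph over a plane is known from monotone dynamical systems~\cite{MPS}, and it is related to Minty's parametrization of monotone sets~\cite{Minty}.

\section{Preliminaries}\label{sec:prelim}

This section sets up the geometry of simple discs, their Crofton measure and the class of functions in Theorem~\ref{thm:disc}. It ends with an elementary inequality.

\subsection{Simple discs}

\begin{definition}
A \emph{simple disc} is a uniquely geodesic metric space $M$, homeomorphic to the closed unit disc, such that $\partial M$ has finite length and $[x,y]\setminus\{x,y\}$ lies in the interior $M^\circ$ for all $x,y\in M$.
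\end{definition}

Let $M$ be a simple disc. By uniqueness and the Arzel\`a--Ascoli theorem, $\gamma_{x,y}(t)$ is continuous in $(x,y,t)$. Uniqueness also implies that the intersection of two segments is connected. Every segment $[x,y]$ can be prolonged beyond $y$ to the boundary, possibly in many ways. Indeed, the homotopy $(p,t)\mapsto\gamma_{x,p}(t)$ contracts $\partial M$ to a point, so its image contains $M^\circ$.

A \emph{chord} is a pair $\ell=(p,q)$ of distinct boundary points, identified with the oriented segment $[p,q]$. We write $\Gamma$ for the space of chords and $\bar\ell=(q,p)$. Every segment lies on a chord. Orient $\partial M$. The \emph{left arc} of $(p,q)$ runs from $q$ to $p$ and the \emph{right arc} from $p$ to $q$. Let $L(\ell)$ and $R(\ell)$ be the corresponding components of $M\setminus\ell$, and set $s_\ell=\one_{L(\ell)}-\one_{R(\ell)}$. We use the following facts.
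\begin{enumerate}
\item[(G1)] If $x\notin\ell$, then $s_{\ell'}(x)=s_\ell(x)$ for $\ell'$ near $\ell$.
\item[(G2)] If $y\in\ell$ and $x\in[y,a]\setminus\ell$, then $s_\ell(x)=s_\ell(a)$. Hence the closed sides of $\ell$ are convex.
\item[(G3)] If the left arc of $\ell$ is contained in that of $\ell'$, then $s_\ell\le s_{\ell'}$. Thus $s_{(p,q)}$ is non-decreasing in $p$ and non-increasing in $q$.
\item[(G4)] If $[a,b]$ meets $[a',b']$, then $d(a,b')+d(a',b)\le d(a,b)+d(a',b')$.
\end{enumerate}
Fact (G1) is the continuity of winding numbers, (G2) is the connectedness of intersections, and (G4) is the triangle inequality. In (G3), convexity shows that the connected set $R(\ell')$ misses $\ell$, so $R(\ell')\subset R(\ell)$. Likewise $L(\ell)\subset L(\ell')$.

Two chords \emph{cross} if the endpoints of one lie strictly on different sides of the other. For chords $\gamma$ and $\ell=(p,q)$ we put
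\[
\iota(\gamma,\ell)=\sgn(s_\gamma(q)-s_\gamma(p)).
\]
This is non-zero exactly when the chords cross or have precisely one common endpoint. For crossing chords $\iota(\ell,\gamma)=-\iota(\gamma,\ell)$.

A \emph{box} is a set $Q=A\times B\subset\Gamma$, where $A$ and $B$ are disjoint closed arcs. Arc length on $A$ and $B$ makes it a rectangle in the $(p,q)$-plane, whose boundary $\partial Q$ we orient clockwise. We write $\bar Q=B\times A$.

\subsection{The Crofton measure}

For a box we set
\[
\mu([p,p']\times[q,q'])=d(p,q)+d(p',q')-d(p,q')-d(p',q).
\]
This is non-negative by (G4), additive, and continuous in the corners. It therefore defines a Radon measure $\mu$ on $\Gamma$, which is invariant under reversal and vanishes on the lines $p=\text{const}$ and $q=\text{const}$. If $A_0$ and $B_0$ are the two arcs with endpoints $p$ and $q$, then $\mu(A_0\times B_0)=2d(p,q)$. Cutting $\partial M$ into finer and finer arcs shows that $\mu(\Gamma)$ is at most twice the length of $\partial M$.

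\begin{lemma}\label{lma:crofton}
Let $\ell$ be a chord. Then $\mu$-almost every chord meets $\ell$ in at most one point, and for all $h\in C(M)$
\[
\int_{\{\gamma\text{ crosses }\ell\}}h(\gamma\cap\ell)\,\der\mu(\gamma)=4Ih(\ell).
\]
\end{lemma}

\begin{proof}
For distinct $y,y'\in M^\circ$ let $W=\{\gamma:s_\gamma(y)=1,\ s_\gamma(y')=-1\}$, an open set. We first show that
\begin{equation}\label{eq:separate}
\mu(W)\le2d(y,y').
\end{equation}
Take a chord through $y$ and then $y'$, with right arc $A_0$ and left arc $B_0$. By (G2) we have $W\subset A_0\times B_0$. Put $\psi(a)=d(a,y)-d(a,y')$. If $a<a'$ in $A_0$, then $[a,y']$ and $[a',y]$ lie in the closed right side of the chord, and their endpoints alternate on its boundary. They therefore meet, and (G4) shows that $\psi$ is non-decreasing on $A_0$.

Suppose in addition that $b<b'$ in $B_0$ and that $(a,b'),(a',b)\in W$. Then $[a',y]$ meets $[a,b']$, and $[a,y']$ meets $[a',b]$. Two applications of (G4) give
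\[
\mu([a,a']\times[b,b'])\le\psi(a')-\psi(a).
\]
Now partition $A_0$ into arcs $A_i$ and let $W_i=\{b:A_i\times\{b\}\subset W\}$. Then $\mu(A_i\times W_i)$ is at most the increment of $\psi$ on $A_i$, and these increments add up to $2d(y,y')$. Each point of $W$ lies in $\bigcup_iA_i\times W_i$ once the partition is fine enough, so Fatou's lemma gives~\eqref{eq:separate}.

Next let $J\subset\ell$ be a non-degenerate segment with midpoint $z$. All chords containing $J$ coincide with $J$ in a fixed metric ball around $z$. By the Schoenflies theorem this ball contains a neighbourhood of $z$ which $J$ cuts into two connected halves. Both sides of a chord containing $J$ accumulate at $z$, so the halves lie on different sides of that chord. Applying~\eqref{eq:separate} to points of the two halves tending to $z$, we see that the chords containing $J$ form a null set. Using countably many segments $J$ proves the first claim.

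Finally let $A_0$ and $B_0$ be the right and left arcs of $\ell=(p,q)$. Push $\mu|_{A_0\times B_0}$ forward by $\gamma\mapsto\gamma\cap\ell$. The result is a measure on $\ell\setminus\{p,q\}$ of mass $2d(p,q)$. By (G2) and~\eqref{eq:separate} it is at most $2\,\der s$ on open subsegments, so it equals $2\,\der s$. The reversed chords contribute the same amount.
\end{proof}

\subsection{Functions of finite mean variation}\label{sec:functions}

The \emph{mean variation} of $f\in C(M)$ is $\int_\Gamma\Var(f|_\gamma)\,\der\mu(\gamma)$. It is finite for Lipschitz functions because $\mu$ is finite. On a smooth simple surface it is a constant multiple of $\int\abs{\nabla f}$.

Let $f$ have finite mean variation. For almost every $\gamma$ the derivative of $f$ along $\gamma$ is a signed measure $\sigma_\gamma$ on $M$, carried by $\gamma$ and without atoms. Define the finite measure
\[
m=\int_\Gamma\abs{\sigma_\gamma}\,\der\mu(\gamma).
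\]
We have $m(\partial M)=0$, and lemma~\ref{lma:crofton} gives
\begin{equation}\label{eq:null}
m(\ell)=0\quad\text{for every chord }\ell.
\end{equation}
By disintegration there are signed measures $\sigma^x$ of total variation one, carried by the chords through $x$, so that
\[
\sigma_\gamma(\der x)\,\mu(\der\gamma)=\sigma^x(\der\gamma)\,m(\der x).
\]
The same identity holds for the total variations.

\subsection{An inequality for plane vectors}

We write $v\wedge w=\det(v,w)$ for $v,w\in\R^2$.

\begin{lemma}\label{lma:vectors}
Let $w_1,\dots,w_k\in\R^2$ satisfy $w_i\wedge w_j\ge0$ for $i<j$. Let $\abs{c_j}\le1$ and $w=\sum_jc_jw_j$. Then
\[
\sum_{i<j}c_ic_j\,w_i\wedge w_j\le\sum_j\abs{w\wedge w_j}.
\]
\end{lemma}

\begin{proof}
The vectors lie in a closed half-plane bounded by the line through the first non-zero one. It is thus enough to prove
\[
\sum_{i,j}c_ic_j\abs{w_i\wedge w_j}\le2\sum_j\abs{w\wedge w_j}
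\]
for arbitrary vectors in a closed half-plane. By rotation and continuity we may assume that $w_j=a_j(1,v_j)$ with $a_j>0$. For any $v_0\in\R$ the number $\abs{v_i-v_0}+\abs{v_j-v_0}-\abs{v_i-v_j}$ is twice the length of the intersection of the intervals from $v_0$ to $v_i$ and from $v_0$ to $v_j$. These numbers therefore form a positive semidefinite matrix. With $b=\sum_ic_ia_i$ this gives
\[
\sum_{i,j}c_ic_ja_ia_j\abs{v_i-v_j}\le2b\sum_jc_ja_j\abs{v_j-v_0}.
\]
If $b=0$, we are done. Otherwise choose $v_0$ so that $w=b(1,v_0)$. Then $\abs b\,a_j\abs{v_j-v_0}=\abs{w\wedge w_j}$.
\end{proof}

\section{The energy argument on a simple disc}\label{sec:disc}

Throughout this section $M$ is a simple disc and $f$ is a continuous function of finite mean variation with $f|_{\partial M}=0$. The measures $\sigma_\gamma$, $\sigma^x$ and $m$ are those of section~\ref{sec:functions}. Almost every point, or pair of points, refers to $m$, or to $m\times m$. The outcome is the pair of propositions~\ref{prop:identity} and~\ref{prop:sign}.

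\subsection{Chords through generic points}

We call $x\in M^\circ$ \emph{regular} if any two chords through $x$ cross or have a common endpoint.

\begin{lemma}\label{lma:generic}
Almost every point is regular. For almost every pair $(x,y)$ there is exactly one chord $\ell_{xy}$ which passes through $x$ and then through $y$. The image of $m\times m$ under $(x,y)\mapsto\ell_{xy}$ vanishes on the lines $p=\text{const}$ and $q=\text{const}$.
\end{lemma}

\begin{proof}
Suppose that two chords through $x$ have four distinct endpoints and do not cross. By (G3) all chords between them pass through $x$, and these form an open set. Hence $x$ lies on a chord from a fixed countable dense family. Such points form a null set by~\eqref{eq:null}.

Fix $y\in M^\circ$ and a countable dense set $D\subset\partial M$. Suppose that $x\ne y$ lies on $[y,a]\cap[y,a']=[y,z]$, where $a\ne a'$ are boundary points. The arc $[a,z]\cup[z,a']$ separates $y$ from some $r\in D$. So $[y,r]$ meets this arc, and by uniqueness it contains $x$. For fixed $y$ such points $x$ form a null set. Thus the initial point of $\ell_{xy}$ is unique for almost every pair, and by symmetry so is the final point.

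If $\ell_{xy}$ starts at a given point $p$, then $x$ lies in the null set $[p,y]$. The same argument applies to final points.
\end{proof}

For a box $Q$ let $\pi_Q$ be the restriction of $m\times m$ to $\{(x,y):\ell_{xy}\in Q\}$. For a Borel set $G\subset M$ put
\[
Z_G(\ell)=m(G\cap L(\ell)).
\]
This function is continuous by (G1) and~\eqref{eq:null}, and monotone in each endpoint by (G3).

\begin{lemma}\label{lma:crossing}
Let $Q$ be a box and let $G,G'\subset M$ be Borel sets. Then
\begin{equation}\label{eq:green}
\oint_{\partial Q}Z_{G'}\,\der Z_G=\pi_Q(G'\times G)-\pi_Q(G\times G').
\end{equation}
Suppose that $H\in C(Q)$ and a bounded Borel function $e\ge0$ satisfy
\begin{equation}\label{eq:control}
\abs{H(\ell)-H(\ell')}\le\int_{L(\ell)\triangle L(\ell')}e\,\der m\quad\text{for all }\ell,\ell'\in Q.
\end{equation}
Then
\begin{equation}\label{eq:defect}
\Big|\oint_{\partial Q}H\,\der Z_G\Big|\le\int\big(e(x)\one_G(y)+\one_G(x)e(y)\big)\,\der\pi_Q(x,y).
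\end{equation}
\end{lemma}

\begin{proof}
Let $T$ be the union of the chords in $Q$. If $y\notin T$, then $s_\ell(y)$ is constant on $Q$. Let $y\in T$ be regular and avoid a countable dense family of chords in $\partial Q$ which includes the corners. This excludes only a null set.

By (G1) and (G3), $s_\ell(y)$ increases from $-1$ to $1$ along the top and right sides of $Q$, and it vanishes there at exactly one chord $\ell_y^+=(p^+,q^+)$. Along the bottom and left sides it decreases, and it vanishes at exactly one chord $\ell_y^-=(p^-,q^-)$. Hence for every continuous $H$
\begin{equation}\label{eq:stieltjes}
\oint_{\partial Q}H\,\der Z_G=\int_{G\cap T}\big(H(\ell_y^+)-H(\ell_y^-)\big)\,\der m(y).
\end{equation}
Since $y$ is regular, the chords of $Q$ through $y$ are totally ordered in the product order. By the uniqueness of $\ell_y^\pm$ they all lie between $\ell_y^-$ and $\ell_y^+$.

Let $x\notin\ell_y^-\cup\ell_y^+$ be such that $\ell_{xy}=(a,b)$ is unique. By (G2) the points $x$ and $a$ lie strictly on the same side of each of $\ell_y^\pm$. So $x\in L(\ell_y^+)\setminus L(\ell_y^-)$ if and only if $p^-<a<p^+$. This holds if $\ell_{xy}\in Q$. Conversely, suppose that it holds. As $\ell_{xy}$ crosses or shares an endpoint with each of $\ell_y^\pm$, the point $b$ lies in the closed left arc of $\ell_y^-$ and in the closed right arc of $\ell_y^+$. Thus $q^-\le b\le q^+$ and $\ell_{xy}\in Q$.

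In the same way $x\in L(\ell_y^-)\setminus L(\ell_y^+)$ if and only if $\ell_{yx}\in Q$. Inserting these two equivalences in~\eqref{eq:stieltjes} proves both claims.
\end{proof}

\subsection{The energy identity}

Define
\[
\Phi(x,\ell)=\int_\Gamma\iota(\gamma,\ell)\,\sigma^x(\der\gamma)\in[-1,1].
\]
In smooth geometry $\Phi(x,\ell)\,m(\der x)$ is, up to a constant, the derivative of $f$ normal to $\ell$ times the area element. The \emph{energy} of $f$ is
\[
E=\iint\Phi(x,\ell_{xy})\,\Phi(y,\ell_{xy})\,\der m(x)\,\der m(y).
\]
Put $F_\gamma(\ell)=f(\gamma\cap\ell)$ if $\gamma$ and $\ell$ cross and meet in one point, and $F_\gamma(\ell)=0$ otherwise. Since $f$ vanishes on $\partial M$, for each $\ell$ and almost every $\gamma$ we have
\begin{equation}\label{eq:ftc}
\sigma_\gamma(L(\ell))=-\sigma_\gamma(R(\ell))=\iota(\gamma,\ell)F_\gamma(\ell).
\end{equation}

\begin{proposition}\label{prop:identity}
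We have $E=16\int_\Gamma I(f^2)\,\der\mu$.
\end{proposition}

\begin{proof}
By~\eqref{eq:null} and Fubini's theorem,
\begin{equation}\label{eq:miss}
\abs{\sigma^x}(\{\gamma:y\in\gamma\})=0\quad\text{for almost every }(x,y).
\end{equation}
Let $x$ be regular, $\ell_{xy}=(p,q)$, $x\in\gamma$ and $y\notin\gamma$. Then $s_\gamma(q)=s_\gamma(y)\ne0$ by (G2), and $\iota(\gamma,\ell_{xy})\ne0$ by regularity. So $\iota(\gamma,\ell_{xy})=s_\gamma(y)$. Consequently, almost everywhere,
\[
\Phi(x,\ell_{xy})=\int s_\gamma(y)\,\sigma^x(\der\gamma),\qquad
\Phi(y,\ell_{xy})=-\int s_{\gamma'}(x)\,\sigma^y(\der\gamma').
\]
Fubini's theorem and~\eqref{eq:ftc} now give
\begin{align*}
E&=-\iint\Big(\int s_{\gamma'}\,\der\sigma_\gamma\Big)\Big(\int s_\gamma\,\der\sigma_{\gamma'}\Big)\,\der\mu(\gamma)\,\der\mu(\gamma')\\
&=4\iint F_\gamma(\gamma')^2\,\der\mu(\gamma)\,\der\mu(\gamma').
\end{align*}
Apply lemma~\ref{lma:crofton} to the inner integral.
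\end{proof}

The next lemma restates the equation $If=0$ on a box.

\begin{lemma}\label{lma:constraint}
Suppose that $If=0$. Let $Q=A\times B$ be a box and put $e_Q(x)=\abs{\sigma^x}(Q\cup\bar Q)$. There is a Borel function $\Phi_Q\colon M\to[-1,1]$ with the following properties.
\begin{enumerate}
\item If $x$ is regular, $\ell\in Q$ and $x\in\ell$, then $\abs{\Phi(x,\ell)-\Phi_Q(x)}\le e_Q(x)$.
\item The function $H(\ell)=\int_{L(\ell)}\Phi_Q\,\der m$ satisfies~\eqref{eq:control} with $e=e_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\gamma\notin Q\cup\bar Q$, then $s_\gamma$ is a non-zero constant on at least one of $A$ and $B$. So there is a sign $\iota_Q(\gamma)$ such that $\iota(\gamma,\ell)\in\{0,\iota_Q(\gamma)\}$ for all $\ell\in Q$. Set
\[
\Phi_Q(x)=\int_{\Gamma\setminus(Q\cup\bar Q)}\iota_Q(\gamma)\,\sigma^x(\der\gamma).
\]
If such a $\gamma$ meets $\ell\in Q$ at a regular point, then $\iota(\gamma,\ell)\ne0$. This proves the first claim.

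By lemma~\ref{lma:crofton} and~\eqref{eq:ftc}, for $\ell\in Q$,
\[
0=4If(\ell)=H(\ell)+\int_{Q\cup\bar Q}F_\gamma(\ell)\,\der\mu(\gamma).
\]
It remains to show that for fixed $\ell,\ell'$ and almost every $\gamma$
\[
\abs{F_\gamma(\ell)-F_\gamma(\ell')}\le\abs{\sigma_\gamma}(S\triangle S'),
\]
where $S=\gamma\cap L(\ell)$ and $S'=\gamma\cap L(\ell')$. The left side equals $\abs{\sigma_\gamma(S)-\sigma_\gamma(S')}$ unless $\gamma$ crosses both chords with opposite signs. In that case it equals $\abs{\sigma_\gamma(S)+\sigma_\gamma(S')}$, and one of $S,S'$ is an initial and the other a final part of $\gamma$. These parts are disjoint or cover $\gamma$. As $\sigma_\gamma(\gamma)=0$, in both cases $\sigma_\gamma(S)+\sigma_\gamma(S')=\pm\sigma_\gamma(S\triangle S')$.
\end{proof}

\subsection{Lipschitz coordinates on a box}

The following lemma takes the place of the positivity of the index form.

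\begin{lemma}\label{lma:box}
Let $Q=A\times B$ be a box whose arcs have length at most $\rho$. Fix $p_Q\in A$ and put $t=d(p_Q,\cdot)$. Let $J_1<\dots<J_k$ be intervals at mutual distances greater than $6\rho$, and let $G_j=t^{-1}(J_j)$. Let $\abs{c_j}\le1$, and suppose that $H=\sum_jc_jZ_{G_j}$ satisfies~\eqref{eq:control} for some $e$. Then
\[
\sum_{i\ne j}c_ic_j\,\pi_Q(G_i\times G_j)\le\int\big(e(x)+e(y)\big)\,\der\pi_Q(x,y).
\]
\end{lemma}

\begin{proof}
Write $Z_j=Z_{G_j}$ for $1\le j\le k$, and add the functions $Z_0(p,q)=p$ and $Z_{k+1}(p,q)=-q$, using arc length on $A$ and $B$.

\emph{Step 1: at most one sign change.} Let $\ell=(p,q)$ and $\ell'=(p',q')$ be in $Q$, and put $\Delta_j=Z_j(\ell')-Z_j(\ell)$. We claim that, possibly after exchanging the chords, there is $j_0\in\{0,\dots,k+1\}$ with
\begin{equation}\label{eq:onechange}
(j-j_0)\Delta_j\le0\quad\text{for all }j.
\end{equation}
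If $p\le p'$ and $q\ge q'$, then all $\Delta_j$ are non-negative by (G3), and $j_0=k+1$ works. The remaining case, up to exchange, is $p<p'$ and $q<q'$. Then $\Delta_0>0>\Delta_{k+1}$, and the chords have a common point $z$.

If $x\in L(\ell')\cap R(\ell)$, prolong $[z,x]$ to a boundary point $a$. By (G2) we have $p<a<p'$, and so
\[
t(x)\le d(a,x)+\rho\le d(a,z)+\rho\le t(z)+2\rho.
\]
If $x\in L(\ell)\cap R(\ell')$, then similarly $x\in[z,b]$ with $q<b<q'$, and
\[
t(x)\ge t(b)-d(z,b)\ge d(p,q)-d(z,q)-3\rho\ge t(z)-4\rho.
\]
By~\eqref{eq:null} it follows that $\Delta_j\ge0$ if $J_j$ lies below the interval $[t(z)-4\rho,t(z)+2\rho]$, and $\Delta_j\le0$ if $J_j$ lies above it. At most one $J_j$ meets this interval, which proves~\eqref{eq:onechange}.

\emph{Step 2: coordinates.} Define $\zeta\colon Q\to\R^2$ by
\[
\zeta=\Big(\sum_{j=0}^{k+1}Z_j,\ \sum_{j=0}^{k+1}jZ_j\Big).
\]
By~\eqref{eq:onechange},
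\[
\sum_{j\ne j_0}\abs{\Delta_j}\le\Big|\sum_j(j-j_0)\Delta_j\Big|\le(k+2)\abs{\zeta(\ell')-\zeta(\ell)}.
\]
The first component of $\zeta$ then controls $\Delta_{j_0}$ as well. Since $Z_0$ and $Z_{k+1}$ determine the chord, $\zeta$ is a homeomorphism onto its image. Moreover $Z_j=\Lambda_j\circ\zeta$ for Lipschitz functions $\Lambda_j$, which we extend to $\R^2$.

For a box $Q'\subset Q$ the set $\zeta(Q')$ is the closed region bounded by the Jordan curve $\zeta(\partial Q')$. This curve is rectifiable because each $Z_j$ is monotone on each side of $Q'$. After composing $\zeta$ with a reflection if necessary, all these curves are positively oriented. Let $\tau$ be the pull-back of Lebesgue measure by $\zeta$, and let $w_j=(\nabla\Lambda_j)\circ\zeta$. These vectors exist $\tau$-almost everywhere by Rademacher's theorem. Green's theorem, applied to mollifications of the $\Lambda_j$, gives in the limit
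\begin{equation}\label{eq:jacobian}
\oint_{\partial Q'}Z_i\,\der Z_j=\int_{Q'}w_i\wedge w_j\,\der\tau.
\end{equation}

\emph{Step 3: the inequality.} If $\ell_{xy}\in Q$, then $t(y)\ge t(x)-2\rho$. Hence $\pi_Q(G_j\times G_i)=0$ for $1\le i<j\le k$. For these indices~\eqref{eq:green} and~\eqref{eq:jacobian} give
\[
\int_{Q'}w_i\wedge w_j\,\der\tau=\pi_{Q'}(G_i\times G_j)\ge0
\]
for all boxes $Q'\subset Q$. Thus $w_i\wedge w_j\ge0$ $\tau$-almost everywhere.

Let $w=\sum_{j=1}^kc_jw_j$. By~\eqref{eq:defect} and~\eqref{eq:jacobian},
\[
\Big|\int_{Q'}w\wedge w_j\,\der\tau\Big|\le\int\big(e(x)\one_{G_j}(y)+\one_{G_j}(x)e(y)\big)\,\der\pi_{Q'}.
\]
As functions of $Q'$, both integrals are finite measures that vanish on the boundaries of boxes. We may therefore move the absolute value inside the integral on the left. Summing over $j$ gives
\[
\int_Q\sum_{j=1}^k\abs{w\wedge w_j}\,\der\tau\le\int\big(e(x)+e(y)\big)\,\der\pi_Q.
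\]
Now apply lemma~\ref{lma:vectors} to $w_1,\dots,w_k$ pointwise and integrate.
\end{proof}

\subsection{The sign of the energy}

\begin{proposition}\label{prop:sign}
If $If=0$, then $E\le0$.
\end{proposition}

\begin{proof}
Fix $\delta\in(0,1)$. Below $C$ depends only on $m(M)$. By density of continuous functions in $L^1$, there is a continuous $\Psi\colon M\times\partial M\times\partial M\to[-1,1]$ with
\[
\iint\big(\abs{\Phi-\Psi}(x,\ell_{xy})+\abs{\Phi-\Psi}(y,\ell_{xy})\big)\,\der m\,\der m<\delta.
\]
Let $h>0$ be small and put $\rho=\delta h/7$. Partition $\partial M$ into closed arcs of length at most $\rho$, and consider the boxes $Q$ formed by two disjoint arcs of the partition. By lemma~\ref{lma:generic} the measures $\pi_Q$ are mutually singular.

For each $Q$ define $G_j$ as in lemma~\ref{lma:box}, using those finitely many intervals
\[
J_j=[\theta+jh,\ \theta+(j+1-\delta)h],\qquad j\in\mathbb Z,
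\]
which meet $t(M)$. The gaps have length $7\rho$. Averaging over $\theta\in[0,h]$ shows that $\theta$ can be chosen so that $x$ or $y$ lies outside $\bigcup_jG_j$ on at most a fraction $2\delta$ of the mass of $\pi_Q$.

By the uniform continuity of $\gamma_{p,q}$, the diameters of the sets
\[
K_j=\{(x,\ell):\ell\in Q,\ x\in\ell\cap G_j\}
\]
tend to zero as $h\to0$, uniformly in $Q$ and $j$. For small $h$ we can thus choose $c_j\in[-1,1]$ with $\abs{\Psi-c_j}\le\delta$ on $K_j$. The functions $c_Q=\sum_jc_j\one_{G_j}$ then satisfy
\begin{equation}\label{eq:approx}
\sum_Q\int\big(\abs{\Phi(x,\ell_{xy})-c_Q(x)}+\abs{\Phi(y,\ell_{xy})-c_Q(y)}\big)\,\der\pi_Q\le C\delta.
\end{equation}

If $\ell_{xy}$ is in none of the boxes, then $d(x,y)\le2\rho$. If $\ell_{xy}\in Q$ and $x,y$ are in the same $G_j$, then $d(x,y)\le h+2\rho$. Since $m$ has no atoms, the measure of these pairs is $o(1)$ as $h\to0$. Therefore
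\[
E\le\sum_Q\sum_{i\ne j}c_ic_j\,\pi_Q(G_i\times G_j)+C\delta+o(1).
\]
By lemma~\ref{lma:constraint} we can apply lemma~\ref{lma:box} on $Q$ with $e=\abs{c_Q-\Phi_Q}+e_Q$. For regular $x\in\ell\in Q$ we have $e(x)\le\abs{c_Q(x)-\Phi(x,\ell)}+2e_Q(x)$. With~\eqref{eq:approx} this gives
\[
E\le2\sum_Q\int\big(e_Q(x)+e_Q(y)\big)\,\der\pi_Q+C\delta+o(1).
\]
If $\ell_{xy}\in Q$, then $e_Q(x)$ is at most the $\abs{\sigma^x}$-measure of the chords whose endpoints are within $\rho$ of those of $\ell_{xy}$ or $\ell_{yx}$. As $\rho\to0$ this tends to $\abs{\sigma^x}(\{\ell_{xy},\ell_{yx}\})$, which vanishes almost everywhere by~\eqref{eq:miss}. The same holds for $e_Q(y)$. By dominated convergence, letting $h\to0$ gives $E\le C\delta$. As $\delta$ was arbitrary, $E\le0$.
\end{proof}

\section{The energy argument for continuous metric tensors}\label{sec:manifold}

In this section $(M,g)$ is as in Theorem~\ref{thm:manifold}. It is contractible along geodesics, and hence orientable. Gradients and integrals on $\partial M$ refer to a fixed smooth metric. The plan is to regularize only in the boundary variable, in which the direction of a geodesic is Lipschitz.

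\subsection{Directions of geodesics}

\begin{lemma}\label{lma:directions}
We can orient $M$ and $\partial M$ so that for almost every $x\in M^\circ$ there is a map $\xi=\xi_x$ from $\partial M$ to the unit sphere of $T_x^*M$ with the following properties.
\begin{enumerate}
\item We have $\abs{\xi(p)-\xi(p')}\le Cd(p,p')/d(p,x)$, with $C$ independent of $x$.
\item The unit speed path from $p$ to $x$ arrives with velocity dual to $\xi(p)$. If $d(p,\cdot)$ is differentiable at $x$, its differential is $\xi(p)$.
\item The map $\xi$ has degree one, and its Jacobian is non-negative almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Use oriented coordinates centred at $x$ in which $g(x)$ is Euclidean. By continuity of $g$ we have $d(y,z)=(1+o(1))\abs{y-z}$ as $y,z\to x$. Suppose that $d(p,\cdot)$ is differentiable at $x$, with gradient $v$. Then $\abs v\le1$, and as $t\to0$
\[
\langle v,\gamma_{x,p}(t)\rangle=-td(x,p)+o(t),\qquad\abs{\gamma_{x,p}(t)}=td(x,p)+o(t).
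\]
Hence $\abs v=1$ and $t^{-1}\gamma_{x,p}(t)\to-d(x,p)v$. For almost every $x$ this applies to a dense set of points $p$. By~\eqref{eq:L} the maps $p\mapsto t^{-1}\gamma_{x,p}(t)$ then converge uniformly to a $C_0$-Lipschitz map $\lambda$ with $\abs{\lambda(p)}=d(x,p)$. The first two claims hold for $\xi=-\lambda/\abs\lambda$.

We prove the third claim for $-\xi$ and the boundary orientation. It then holds for $\xi$, after reversing the orientation of $\partial M$ if the antipodal map requires it.

The maps $p\mapsto\gamma_{x,p}(t)$, $0<t\le1$, form a homotopy in $M\setminus\{x\}$. The class of $\partial M$ in $H_{n-1}(M\setminus\{x\})\cong\mathbb Z$ is that of a small sphere around $x$. So $-\xi$ has degree one.

Attach a collar $\partial M\times[0,\infty)$ to $M$. Put $X(t,p)=\gamma_{x,p}(t)$ for $0<t\le1$ and $X(t,p)=(p,t-1)$ for $t\ge1$. Suppose that $\xi$ is differentiable at $p_0$ with non-zero Jacobian. Choose a small closed ball $U$ around $p_0$ in which $\xi$ takes the value $\xi(p_0)$ only at $p_0$. If $p\in U$ and $X(t,p)=X(t_0,p_0)$, then $(t,p)=(t_0,p_0)$. Indeed, this is clear in the collar, and two segments from $x$ that meet again have the same initial direction.

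The degree of $X$ on $[t_0/2,2t_0]\times U$ at $X(t_0,p_0)$ is therefore defined and independent of $t_0$. It equals one for $t_0>2$. As $t_0\to0$, the maps $(s,p)\mapsto t_0^{-1}X(t_0s,p)$ converge uniformly on $[1/2,2]\times U$ to $s\lambda(p)$. The degree of this limit at $\lambda(p_0)$ is the sign of the Jacobian of $-\xi$ at $p_0$. That sign is thus positive.
\end{proof}

\subsection{An identity on the boundary}

Let $V$ be an oriented Euclidean space of dimension $n$. The determinant of $n$ forms with values in $V$ is defined using wedge products of their components. For $\xi,\eta\colon\partial M\to V$ with $\abs\xi=1$ we put $F=\langle\eta,\xi\rangle$ and
\begin{gather*}
\Omega=\frac{\det(\xi,\der\xi,\dots,\der\xi)}{(n-1)!},\qquad
\beta=\frac{\det(\xi,\eta,\der\xi,\dots,\der\xi)}{(n-2)!},\\
\Theta=\frac{\det(\eta,\der\eta,\der\xi,\dots,\der\xi)}{(n-2)!}.
\end{gather*}
The form $\Omega$ is the pull-back of the volume form of the sphere by $\xi$.

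\begin{lemma}\label{lma:sphere}
If $\xi$ is Lipschitz and $\eta$ is smooth, then
\[
\int_{\partial M}\Theta=\int_{\partial M}\big((n-1)F^2+\abs{\eta-F\xi}^2\big)\Omega-2\int_{\partial M}\der F\wedge\beta.
\]
\end{lemma}

\begin{proof}
Let $w=\eta-F\xi$. The weak derivative of $F\beta$ is given by the Leibniz rule and has integral zero. It is thus enough to show that almost everywhere
\[
\Theta=\big((n-1)F^2+\abs w^2\big)\Omega+\der(F\beta)-2\,\der F\wedge\beta.
\]
Both sides depend continuously on the values and first derivatives of $\xi$ and $\eta$ at a point. We may therefore assume that $\der\xi$ is injective, and then that $\xi$ is the identity map of the sphere. In this case $\beta$ is the contraction of $\Omega$ with $w$, and in an orthonormal tangent frame $(e_i)$
\begin{align*}
\Theta/\Omega&=\sum_i\big(F\langle\partial_i\eta,e_i\rangle-w_i\langle\partial_i\eta,\xi\rangle\big)\\
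&=(n-1)F^2+F\operatorname{div}w-\langle w,\nabla F\rangle+\abs w^2.
\end{align*}
This is the claimed formula.
\end{proof}

\subsection{Regularization}

Let $k_\eps(p,p')\ge0$ be a standard radial mollifier on $\partial M$ at scale $\eps$, normalized so that $\int k_\eps(p,p')\,\der p'=1$. Then $\abs{\nabla_pk_\eps}\le C\eps^{-n}$. We write $v^\eps(p)=\int k_\eps(p,p')v(p')\,\der p'$. If $v$ is Lipschitz, then $\nabla v^\eps\to\nabla v$ boundedly and almost everywhere. We need the following form of Friedrichs' commutator lemma.

\begin{lemma}\label{lma:friedrichs}
Let $\xi=\xi_x$ be as in lemma~\ref{lma:directions}. Let $\eta\colon\partial M\to T_x^*M$ be bounded and measurable, with $\langle\eta,\xi\rangle=c$ almost everywhere for a constant $c$. Then $F_\eps=\langle\eta^\eps,\xi\rangle$ tends uniformly to $c$, and $\der F_\eps\to0$ almost everywhere. Moreover $\abs{\der F_\eps(p)}\le C\|\eta\|_\infty/d(p,x)$.
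\end{lemma}

\begin{proof}
We have
\[
F_\eps(p)-c=\int k_\eps(p,p')\langle\eta(p'),\xi(p)-\xi(p')\rangle\,\der p'.
\]
This gives the uniform convergence, and also
\[
\der F_\eps(p)=\int\der_pk_\eps(p,p')\langle\eta(p'),\xi(p)-\xi(p')\rangle\,\der p'+\langle\eta^\eps(p),\der\xi(p)\rangle.
\]
The bound now follows from lemma~\ref{lma:directions}. At a Lebesgue point $p$ of $\eta$ we can replace $\eta(p')$ and $\eta^\eps(p)$ by $\eta(p)$ with an error $o(1)$. What remains is $\langle\eta(p),\der\xi(p)-\der\xi^\eps(p)\rangle$, which tends to zero almost everywhere.
\end{proof}

\section{Proofs of main theorems}

We now combine the results of sections~\ref{sec:disc} and~\ref{sec:manifold}.

\begin{proof}[Proof of theorem~\ref{thm:disc}]
Suppose that $If=0$. Since $If(p,q)/d(p,q)\to f(p)$ as $q\to p$, the function $f$ vanishes on $\partial M$. Propositions~\ref{prop:identity} and~\ref{prop:sign} give $\int_\Gamma I(f^2)\,\der\mu\le0$. Hence $f$ vanishes identically on $\mu$-almost every chord. For an arbitrary chord $\ell$, lemma~\ref{lma:crofton} with $h=f^2$ then gives $I(f^2)(\ell)=0$. Every point lies on a chord, so $f=0$.
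\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:manifold}]
On $\partial M\times M$ define $S(p,x)=d(p,x)$ and
\[
u(p,x)=d(p,x)\int_0^1f(\gamma_{p,x}(t))\,\der t.
\]
By~\eqref{eq:L} and the identity $\gamma_{p,x}(t)=\gamma_{x,p}(1-t)$, the function $u$ is Lipschitz. Its restriction to $\partial M\times\partial M$ is $If$. Let $\eta=\der_xu$. Differentiating $u(p,\cdot)$ along $[p,x]$ and using lemma~\ref{lma:directions}, we get
\[
\der_xS=\xi,\qquad\langle\eta,\xi\rangle=f(x)
\]
almost everywhere. Mollify $u$ in $p$, so that $\der_xu^\eps=\eta^\eps$. For almost every $x$ let $\Theta_\eps$ and $\beta_\eps$ be the forms of lemma~\ref{lma:sphere} for $\xi_x$ and $\eta^\eps(\cdot,x)$. Put
\[
E_\eps=\int_M\Big(\int_{\partial M}\Theta_\eps\Big)\,\der\Vol_g(x).
\]

We first bound $E_\eps$ from below. By lemma~\ref{lma:directions} we have $\Omega\ge0$ and $\int\Omega=\abs{S^{n-1}}$. By lemma~\ref{lma:friedrichs} the term $\der F_\eps\wedge\beta_\eps$ tends to zero almost everywhere. It is bounded by a constant times $d(p,x)^{1-n}$, which is integrable on $\partial M\times M$. Lemma~\ref{lma:sphere} and dominated convergence give
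\begin{equation}\label{eq:lower}
\liminf_{\eps\to0}E_\eps\ge(n-1)\abs{S^{n-1}}\int_Mf^2\,\der\Vol_g.
\end{equation}

For the upper bound we integrate first in $x$. Let $\partial_1,\dots,\partial_{n-1}$ be coordinate derivatives in $p$, and let $S_j=\partial_jS$. These functions are bounded, and $\der_xS_j=\partial_j\xi$ in the sense of distributions. So for almost every $p$ the function $S_j(p,\cdot)$ has a representative which is locally Lipschitz on $M\setminus\{p\}$, with gradient at most $C/d(p,\cdot)$. The coefficient of $\der p^1\wedge\dots\wedge\der p^{n-1}$ in $\Theta_\eps\,\der\Vol_g$ is
\[
\sum_i\pm\,\der_xu^\eps\wedge\der_x\partial_iu^\eps\wedge\bigwedge_{j\ne i}\der_xS_j.
\]
Multiply each $S_j$ by a cut-off which vanishes within distance $r$ of $p$, equals one beyond distance $2r$, and has gradient $O(1/r)$. This preserves the gradient bound and makes all the functions Lipschitz on $M$. By Stokes' theorem the integral of the $i$th term over $M$ becomes
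\[
\pm\int_{\partial M}\partial_iu^\eps\,\der_qu^\eps\wedge\bigwedge_{j\ne i}\der_qS_j.
\]
Since $d(p,\cdot)^{2-n}$ is integrable on both $M$ and $\partial M$, we can let $r\to0$. Integrating in $p$ with a partition of unity gives
\[
\abs{E_\eps}\le C\int_{\partial M}\int_{\partial M}\frac{\abs{\nabla_pu^\eps}\abs{\nabla_qu^\eps}}{d(p,q)^{n-2}}\,\der q\,\der p.
\]
On $\partial M\times\partial M$ the gradients of $u^\eps$ converge to those of $If$ boundedly and almost everywhere. Together with~\eqref{eq:lower} this proves~\eqref{eq:stability}.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:cat}]
A CAT(0) space is uniquely geodesic, and comparison with a Euclidean triangle gives~\eqref{eq:L} with $C_0=1$. Thus theorem~\ref{thm:manifold} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alex} R. Alexander. Planes for which the lines are the shortest paths between points. \emph{Illinois J. Math.} 22 (1978), 177--190.

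\bibitem{Amb} R. V. Ambartzumian. A note on pseudo-metrics on the plane. \emph{Z. Wahrsch. Verw. Gebiete} 37 (1976), 145--155.

\bibitem{BG} I. N. Bernstein and M. L. Gerver. A problem of integral geometry for a family of geodesics and an inverse kinematic seismics problem. \emph{Dokl. Akad. Nauk SSSR} 243 (1978), 302--305.

\bibitem{Cos} M. Cossarini. Discrete surfaces with length and area and minimal fillings of the circle. arXiv:2009.02415.

\bibitem{Hartman} P. Hartman. On the local uniqueness of geodesics. \emph{Amer. J. Math.} 72 (1950), 723--730.

\bibitem{IK} J. Ilmavirta and A. Kykk\"anen. Pestov identities and X-ray tomography on manifolds of low regularity. \emph{Inverse Probl. Imaging} 17 (2023). arXiv:2112.05523.

\bibitem{IK2} J. Ilmavirta and A. Kykk\"anen. Tensor tomography on negatively curved manifolds of low regularity. arXiv:2303.08208.

\bibitem{IKL} J. Ilmavirta, A. Kykk\"anen, and K. Lam. Microlocal analysis of the X-ray transform in non-smooth geometry. arXiv:2309.12702.

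\bibitem{KMS} P. Kirkkopelto, M. Manu, and M. Salo. Regularity for the geodesic X-ray transform in nonsmooth geometry. arXiv:2606.14221.

\bibitem{Lam} K. Lam. Determination of DN map from the scattering relation for simple surfaces at low regularity. arXiv:2311.04530.

\bibitem{MPS} J. Mallet-Paret and H. L. Smith. The Poincar\'e--Bendixson theorem for monotone cyclic feedback systems. \emph{J. Dynam. Differential Equations} 2 (1990), 367--421.

\bibitem{Minty} G. J. Minty. Monotone (nonlinear) operators in Hilbert space. \emph{Duke Math. J.} 29 (1962), 341--346.

\bibitem{Muk} R. G. Mukhometov. The reconstruction problem of a two-dimensional Riemannian metric, and integral geometry. \emph{Dokl. Akad. Nauk SSSR} 232 (1977), 32--35.

\bibitem{MR} R. G. Mukhometov and V. G. Romanov. On the problem of finding an isotropic Riemannian metric in an $n$-dimensional space. \emph{Dokl. Akad. Nauk SSSR} 243 (1978), 41--44.

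\bibitem{PSU} G. P. Paternain, M. Salo, and G. Uhlmann. \emph{Geometric Inverse Problems: With Emphasis on Two Dimensions}. Cambridge University Press, 2023.

\end{thebibliography}

\end{document}
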